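# The geometric Bombieri–Lang conjecture for varieties with a big local system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the geometric Bombieri–Lang conjecture over complex function fields for all projective varieties of general type that carry a big complex local system. More strongly, outside a proper closed subset, the height of every algebraic point is bounded linearly by its discriminant. The variety need not be isotrivial, and the local system need neither be semisimple nor extend to the total space of a model.

## 1. Introduction

A complex local system on a projective variety $X$ is *large* if it has infinite monodromy on the normalization of every positive-dimensional subvariety. It is *big* if this holds for the subvarieties through a very general point. We use the same words over any field isomorphic to $\mathbb C$, meaning that the property holds after some such isomorphism. In particular, the geometric generic fibre of a complex family has the property if a very general fibre does.

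Let $\mathrm{Sp}(X)$ be the union of the positive-dimensional subvarieties of $X$ that are not of general type. Brunebarbe [Bru, Theorems 1 and 2] proved the Green–Griffiths–Lang conjecture in the presence of such local systems. In particular, $\mathrm{Sp}(X)$ is closed if $X$ has a large local system, and it is not dense if $X$ is normal, of general type and has a big one. We prove the Diophantine counterpart over function fields.

**Theorem A.** *Let $f:\mathcal X\to S$ be a surjective morphism of integral complex projective varieties with integral geometric generic fibre $X$. Let $L$ and $L_S$ be ample on $\mathcal X$ and $S$. Assume that either*

*(a) $X$ is of general type and a desingularization of $X$ carries a big local system, or*

*(b) $X$ carries a large local system.*

*Then there are a closed subset $\mathcal Z\subset\mathcal X$ and a constant $c$ such that*
$$\deg x^*L\le c\,\big(\max(0,2g(C)-2)+\deg (f\circ x)^*L_S\big)$$
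*for every morphism $x:C\to\mathcal X$ from a smooth connected projective curve with $x(C)\not\subset\mathcal Z$. The geometric generic fibre $Z$ of $\mathcal Z$ satisfies $\mathrm{Sp}(X)\subset Z\ne X$ in case (a), and $Z=\mathrm{Sp}(X)$ in case (b).*

In the next two corollaries, $X$ is a geometrically integral projective variety over $K$ such that $X_{\bar K}$ satisfies (a) or (b).

**Corollary B (geometric Bombieri–Lang).** *Let $K$ be finitely generated over $\mathbb C$. There are finitely many complex varieties $Y_i$ and $K$-rational maps $Y_{i,K}\dashrightarrow X$, birational onto their images, such that every point of $(X\setminus Z)(K)$ is the image of a point of some $Y_i(\mathbb C)$. In particular, if $X$ is of general type and $X(K)$ is dense, then $X$ is birationally constant.*

**Corollary C (height inequality).** *Let $K$ be the function field of a complex curve and $h$ a height on $X$. Then $h(P)\le c\,d(P)+O(1)$ for all $P\in(X\setminus Z)(\bar K)$, where $d(P)=(2g(K(P))-2)/[K(P):K]$.*

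**Corollary D.** *A complex projective variety satisfying (a) or (b) is algebraically hyperbolic modulo $Z$ in the sense of Demailly.*

### Previous results

The geometric Bombieri–Lang conjecture was known in the following cases; see the survey [Xie].

- Curves (Manin, Grauert).
- Subvarieties of abelian varieties (Raynaud, Buium, Hrushovski).
- Varieties with ample cotangent bundle (Noguchi, Martin-Deschamps).
- Hyperbolic varieties that are constant or have a hyperbolically embedded model (Noguchi).
- Varieties finite over an abelian variety (Xie–Yuan [XY], completed by Gao [Gao1]).

The last case, the most recent, concerns abelian monodromy. Like Gao's gcd and abc inequalities [Gao2], it treats points over a fixed function field. When $S$ is a point and $X$ has maximal Albanese dimension, Theorem A is due to Yamanoi [Y2]. For general local systems, [Bru] and [CDY] control entire curves and subvarieties not of general type, but do not bound heights.

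To my knowledge, Corollaries B, C and D are new for general local systems, and Corollary C is new already for ramified covers of non-isotrivial abelian varieties. The constant $c$ is ineffective, and we do not obtain the sharp constant of Vojta's conjecture. Over number fields, proofs of the Vojta and Bombieri–Lang conjectures were announced by Alpöge in December 2026, as reported in arXiv:2612.13015. Nothing here depends on that work.

### Method

A sequence of counterexamples defines a point of $X$ over an ultraproduct. We show that the Zariski closure of this point over the field of "small" functions has no semisimple monodromy. The main difficulty is that a non-rigid local system need not extend to $\mathcal X$, so its spectral one-forms cannot be pulled back to the curves. Two ingredients overcome this.

- A nonzero Kodaira–Spencer class forces the curves to avoid the zeros of a spectral form, up to a negligible error (§4).
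- If that class vanishes, the symplectic geometry of the Higgs moduli space lets us make the periods of the form constant (§5).

## 2. Heights along a sequence of curves

The following formalism is modelled on Nevanlinna theory with moving targets and on the globally valued fields of Ben Yaacov and Hrushovski.

Fix a non-principal ultrafilter on $\mathbb N$. Limits, $o(\cdot)$, $O(\cdot)$ and "almost all $n$" refer to it. Fix smooth connected projective complex curves $C_n$ and numbers $T_n>0$ with $g(C_n)+1=o(T_n)$.

A *cover* is a sequence of finite covers $C'_n\to C_n$ of bounded degree. It is *thin* if $g(C'_n)=o(T_n)$, or equivalently if it has $o(T_n)$ branch points.

Let $\Omega$ be the ultraproduct of the fields $\overline{\mathbb C(C_n)}$. Let $F\subset\Omega$ consist of the sequences of rational functions on some cover whose degrees are $O(T_n)$. Let $k\subset F$ consist of those whose degrees are $o(T_n)$. Both fields are algebraically closed, since the height of a root of a monic polynomial is bounded by the sum of the heights of the coefficients. By cardinality, $k$ is abstractly isomorphic to $\mathbb C$.

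Every element of $k$ lives on a thin cover, as one sees from its discriminant. A compositum of thin covers is thin. We therefore freely replace $C_n$ by thin covers.

Let $X$ be a $k$-variety. A point $x\in X(F)$ is *thin* if it is defined on a thin cover. It is *generic* if it lies in no proper closed $k$-subvariety.

Choose nonconstant $t_n\in\mathbb C(C_n)$ of degree at most $g(C_n)+1$, and put $\partial=d/dt_n$. This derivation preserves $F$ and $k$. Its field of constants $k^\partial$ is the ultrapower of $\mathbb C$.

A sequence of functions $e_n:C'_n\to\mathbb Z$ is *negligible* if $\sum_v|e_n(v)|=o(T_n)$. A sequence of subsets is negligible if it has $o(T_n)$ points. Write $e\lesssim e'$ if $\max(e-e',0)$ is negligible, and $e\approx e'$ if $e-e'$ is negligible. Then $\operatorname{ord}(a)\approx0$ for $a\in k^*$, and $\operatorname{ord}(dt)\approx0$ on a thin cover.

A projective $k$-variety $X$, with any finite amount of extra data, has a projective model $\mathcal X\to B$, where $B$ is a smooth complex projective variety with $\mathbb C(B)\subset k$. This inclusion gives maps $b_n:C_n\to B$ of degree $o(T_n)$. A point $x\in X(F)$ gives maps $x_n:C'_n\to\mathcal X$ over $b_n$. For a closed subscheme $Z\not\ni x$, let $\lambda_Z(x)$ be the order of vanishing of $x_n^{-1}\mathcal I_{\mathcal Z}$. For a line bundle $L$, put
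$$h_L(x)=\lim\frac{\deg x_n^*\mathcal L}{[C'_n:C_n]\,T_n}.$$
A change of model changes these quantities by at most the pull-back of a divisor of $B$, which is negligible. Hence the usual rules for heights [Sil] hold in the following form.

**(H1)** Up to $\approx$, $\lambda$ is functorial and additive. If $\operatorname{Supp}Z\subset\operatorname{Supp}Z'$, then $\lambda_Z\lesssim c\lambda_{Z'}$ for some $c$. For an effective Cartier divisor $D$, one has $h_D(x)=0$ if and only if $\lambda_D(x)\approx0$.

**(H2)** For $L$ ample, $h_L(x)\ge0$, with equality if and only if $x\in X(k)$. So $h$ depends only on numerical classes. If $x$ is generic and $h_L(x)\le0$, then $\kappa(X,L)\le0$, because a ratio of two sections of $mL$ takes at $x$ a value in $k$.

**(H3)** If $X'\to X$ is finite and étale outside $Z\subset X$, and $x$ is thin with $\lambda_Z(x)\approx0$, then every lift of $x$ is thin.

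Let $U$ be quasi-projective. Call $x\in U(F)$ *integral* if $\lambda_{\bar U\setminus U}(x)\approx0$ for a compactification $\bar U$. Equivalently, given a finite affine cover $(U_i)$, the curve can be partitioned into sets $P_i$ such that $\operatorname{ord}\varphi(x)\gtrsim0$ on $P_i$ for every $\varphi\in\mathcal O(U_i)$. Integrality is preserved by morphisms and lifts along proper morphisms. Integral points of affine varieties are $k$-points. The rules for $\lambda$ apply to integral points.

For $U$ smooth, let $\tau U\to U$ be the $T_U$-torsor whose sections are the derivations of $\mathcal O_U$ extending $\partial$. It is functorial in $U$. A point $x\in U(F)$ has a canonical lift $\partial x\in\tau U(F)$.

**(H4)** If $x$ is thin and integral, then $\partial x$ is integral. Indeed, $\operatorname{ord}(\partial a)\ge2\min(0,\operatorname{ord}a)-\operatorname{ord}(dt)$ for every function $a$.

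## 3. Abelian varieties

**Theorem 3.1.** *Let $A$ be an abelian variety over $k$ and $x\in A(F)$ a thin point.*

1. *The Zariski closure of $x$ over $k$ is a translate of an abelian subvariety.*
2. *If $x$ is generic and $Z\subset A$ has codimension at least two, then $\lambda_Z(x)\approx0$.*
3. *If $x$ is generic and $D\subset A$ is a reduced divisor, then $\lambda_D(x)\lesssim1$.*

### Lifting to the universal extension

Let $g=\dim A\geq 1$, and let $A^\natural\to A$ be the universal vector extension, of dimension $2g$. Write $A^\natural=\mathbb P(\mathcal E)\setminus H$, where $0\to\mathcal O_A\to\mathcal E\to\mathcal O_A^g\to0$ and $H\in|\mathcal O(1)|$. The divisor $H$ is nef and $H^{g+1}=0$.

The point $x$ has a thin integral lift $\tilde x\in A^\natural(F)$. To see this, extend the $g$ classes in $H^1(A,\mathcal O)$ defining the torsor to classes in $H^1(\mathcal A,\mathcal O(\Delta))$ on a projective model. Here $\Delta$ is the pull-back of a suitable effective divisor of $B$. Their pull-backs to $C_n$ vanish once we allow $2g(C_n)$ further poles. This gives a lift with $\lambda_H(\tilde x)\approx0$. It has finite height because $H$ is relatively ample.

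In a complex family, the fibres of the universal extension are $H_1(\mathcal A_b,\mathbb C)/H_1(\mathcal A_b,\mathbb Z)$. The resulting local trivializations define an algebraic connection, which induces the Gauss–Manin connection on the Lie algebra [MM, BP]. We obtain a derivation $\xi_0$ of $\mathcal O_{A^\natural}$ extending $\partial$, and a splitting $\tau A^\natural=A^\natural\times\operatorname{Lie}A^\natural$.

By (H4), the second component $b$ of $\partial\tilde x$ is a $k$-point. Regard $b$ as an invariant vector field and put $\xi=\xi_0+b$. Then
$$(\xi\varphi)(\tilde x)=\partial(\varphi(\tilde x)).\tag{1}$$
Call a $k$-subvariety $Z\subset A^\natural$ *invariant* if its ideal is $\xi$-stable. In that case $Z-\tilde x$ is $\xi_0$-invariant. Therefore:

$(*)$ For almost all $n$, the family $Z-\tilde x$ is constant in the above trivializations, over small discs in a dense open subset of $C_n$.

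*Proof of part 1.* The closure $P$ of $\tilde x$ is invariant by (1). By $(*)$, the subspace $T_{\tilde x}P\subset\operatorname{Lie}A^\natural\otimes F$ is stable under the Gauss–Manin connection.

We may assume that $B$ has normal crossing boundary and that the local monodromies are unipotent. The pull-back to $C_n$ of Deligne's extension then has nilpotent residues, so all its flat subbundles have degree zero. Thus the Gauss map of $P$ takes at $\tilde x$ a value of height zero.

By (H2) this value is a $k$-point, so the Gauss map is constant. Hence $P$ is a coset of an algebraic subgroup, and so is its image in $A$. ∎

From now on $x$ is generic. Then $\tilde x$ is generic too, since no proper subgroup of $A^\natural$ surjects onto $A$.

**Lemma 3.2.** *Every nonempty irreducible invariant subvariety $Z\subset A^\natural$ dominates $A$.*

The proof adapts an argument of Buium [Bui] and uses two classical theorems.

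- *Kobayashi–Ochiai* [KO]. Let $p$ be a holomorphic map from a Zariski open subset of a projective manifold to a projective variety of general type. If $dp$ is somewhere surjective, then $p$ extends meromorphically.
- *Manin's theorem of the kernel* [Man, Ch, BP]. An algebraic section of an abelian scheme over a complex curve that is locally the image of a horizontal section of the universal extension has Néron–Tate height zero.

*Proof.* Suppose that the closure $W$ of the image of $Z$ is not $A$. Put $A'=A/\operatorname{Stab}(W)\neq0$, and let $W'$ and $x'$ be the images of $W$ and $x$. Since $W'$ has trivial stabilizer, it is a point or of general type, by Ueno's theorem. Let $A_1\subset A'$ be the abelian subvariety generated by $W'-W'$.

Fix $n$ and a small disc around a general point $c_0\in C_n$. By $(*)$, the fibres $(Z-\tilde x)_c$ are identified with one variety $Z_0$. We get holomorphic maps
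$$p_c:Z_0^{\rm reg}\to W'_c-x'(c)$$
with generically surjective differential, depending holomorphically on $c$. By Kobayashi–Ochiai they extend to a smooth compactification $Z^*$. The extensions are morphisms, because the targets lie in abelian varieties.

Choose a base point $z_0\in Z_0^{\rm reg}$ and put $y(c)=p_c(z_0)$. Then $p_c=y(c)+\phi_c\circ\mathrm{alb}$ for a surjective homomorphism $\phi_c:\operatorname{Alb}(Z^*)\to A_{1,c}$. The action of $\phi_c$ on $H_1$ does not depend on $c$, so neither does its kernel.

Put $A_0=A_{1,c_0}$. We obtain a translate $W_0\subset A_0$ of $W'_{c_0}$ and isomorphisms $\iota_c:A_0\to A_{1,c}$ of polarized abelian varieties such that
$$W'_c=x'(c)+y(c)+\iota_c(W_0).$$
Polarized isomorphisms form a finite scheme, and $a=x'+y$ is the unique point with $W'=a+\iota(W_0)$. Hence $\iota$, $a$ and $y$ are algebraic over $\mathbb C(C_n)$. By Manin's theorem, $\hat h(y)=0$.

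Now let $n$ vary. The pairs $(A_0,W_0)$ lie in a bounded family, so they define a pair over $k^\partial$. The same finiteness and uniqueness show that $\iota$ and $a$, a priori defined over $\Omega$, are defined over $k$.

By the Silverman–Tate estimate, $\hat h$ differs from a model height by $O(1+\deg b_n)=o(T_n)$. Thus $\hat h(x'_n)=\hat h(a_n)=o(T_n)$, and $x'\in A'(k)$. This contradicts the genericity of $x$. ∎

The next lemma follows the auxiliary-section method of Yamanoi and Noguchi–Winkelmann–Yamanoi.

**Lemma 3.3.** *If $Z\subset A^\natural$ has codimension at least two, then the set $\{\lambda_Z(\tilde x)>0\}$ is negligible.*

*Proof.* We may assume that $Z$ is integral. Choose $L$ on $A$ so ample that $L$ and $L+H$ are very ample. Each $\operatorname{Sym}^j\mathcal E\otimes L^i$ with $i\geq1$ is an iterated extension of copies of $L^i$, and $H^1(A,L^i)=0$. So for $m\ge2$ and $\ell\ge1$, the bundle $mL+\ell H$ is very ample and has at least $m^g\ell^g/g!$ independent sections.

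Choose $c$ such that $\xi$ raises pole orders along $H$ by at most $c$. We seek a nonzero section $\Phi$ of $mL+\ell H$ whose local expressions $\varphi$ satisfy
$$\xi^j\varphi|_Z=0\qquad(0\le j<\ell).$$
On the subspace where the conditions with index less than $j$ hold, $\Phi\mapsto\xi^j\varphi|_Z$ is a well-defined $k$-linear map to $H^0(\bar Z,mL+(\ell+cj)H)$.

For a very ample bundle, $h^0$ is at most the degree plus the dimension. Since $\dim Z\le2g-2$ and $H^{g+1}=0$, this space has dimension $O(m^{g-2}\ell^g)$ when $m\le\ell$. The total number of conditions is therefore $O(m^{g-2}\ell^{g+1})$. So $\Phi$ exists for $m$ large and $\ell=\lfloor m^{3/2}\rfloor$.

We have $\Phi(\tilde x)\ne0$ by genericity. By (1), outside a negligible set, $\Phi(\tilde x)$ vanishes to order at least $\ell$ wherever $\lambda_Z(\tilde x)>0$. Since $h_H(\tilde x)=0$,
$$\lim\frac{\#\{\lambda_Z(\tilde x)>0\}}{T_n}\le\frac m\ell\,h_L(x).$$
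Let $m\to\infty$. ∎

*Proof of parts 2 and 3.* Let $I$ be the ideal of the preimage of $D$ in $A^\natural$, and let $I_r$ be generated by $I,\xi I,\dots,\xi^rI$. These ideals stabilize to a $\xi$-stable ideal. In characteristic zero the components of its zero set are invariant, so by Lemma 3.2 there are none.

Thus $I_r=\mathcal O$ for some $r$. Locally $1=\sum_{j\le r}a_j\xi^j\varphi$, where $\varphi$ is an equation of $D$. Evaluate at the integral point $\tilde x$, and use (1) and $\operatorname{ord}\partial a\ge\operatorname{ord}a-1-\operatorname{ord}dt$. This gives
$$\lambda_D(x)\lesssim r.$$
Every proper closed subset lies in a divisor, so this bound and Lemma 3.3 give part 2.

The preimage of $D$ is reduced and has no invariant component, so $V(I_1)$ has codimension at least two. Outside a negligible set, $\lambda_D(x)\ge2$ implies $\lambda_{V(I_1)}(\tilde x)>0$. By Lemma 3.3 the set $\{\lambda_D(x)\ge2\}$ is negligible. Together with $\lambda_D(x)\lesssim r$, this gives part 3. ∎

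**Corollary 3.4.** *Let $X$ be a smooth projective $k$-variety with a thin generic point. For any morphism from $X$ to an abelian variety, the middle term $X_1$ of its Stein factorization is an abelian variety.*

*Proof.* By Theorem 3.1(1) we may assume that the morphism is surjective. Let $Y$ be a desingularization of $X_1$, with its thin generic point $y$. Let $R$ be a component of the ramification divisor of $Y\to A$.

If the image of $R$ has codimension at least two, then $\lambda_R(y)\approx0$ by Theorem 3.1(2). Otherwise $2\lambda_R(y)\lesssim1$ by Theorem 3.1(3), and again $\lambda_R(y)\approx0$, because $\lambda_R$ is integer-valued.

So $h_{K_Y}(y)=0$, and $\kappa(Y)=0$ by (H2). A normal variety of Kodaira dimension zero that is finite over an abelian variety is itself abelian [Kaw, Theorem 13]. ∎

## 4. Zeros of multivalued one-forms

**Lemma 4.1.** *Let $P$ be a projective $k$-variety of dimension $e\ge1$ with a generic point $y\in P(F)$, not necessarily thin. Suppose $h_H(y)=0$ for some nonzero nef effective Cartier divisor $H$. Then $\lambda_q(y)\approx0$ for every $q\in P(k)$.*

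*Proof.* For $L$ ample, $(L+rH)^e\ge r$. So for large $m$, some nonzero section of $m(L+rH)$ vanishes at $q$ to order at least $c\,r^{1/e}m$, with $c>0$ independent of $r$. The normalized total mass of $\lambda_q(y)$ is therefore at most $h_L(y)/(c\,r^{1/e})$. Let $r\to\infty$. ∎

Let $w$ be a nonzero invariant one-form on an abelian variety $A$ over $k$. Push out the $T_A$-torsor $\tau A$ along $w$ to get a $\mathbb G_a$-torsor $A_w\to A$. Its class
$$\mathrm{ks}(w)\in H^1(A,\mathcal O)$$
is the contraction of $w$ with the Kodaira–Spencer class of $\partial$. Up to sign, it is the Gauss–Manin derivative $\nabla_\partial w$ modulo $\mathrm{Fil}^1=H^0(A,\Omega^1)$.

**Proposition 4.2.** *Let $\pi:X'\to X$ be a generically finite surjection of smooth projective $k$-varieties. Let $x\in X(F)$ be thin and generic, and let $x'\in X'(F)$ be any lift. Let $0\ne\eta\in H^0(X',\pi^*\Omega^1_X)$ have zero scheme $Z$. Suppose that the one-form on $X'$ defined by $\eta$ equals $a^*w$ for a morphism $a:X'\to A$ with $a(Z)$ finite. Assume one of the following:*

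*(I) $\operatorname{Alb}(X')\to A$ is surjective and $\mathrm{ks}(w)\ne0$.*

*(II) The pair $(A,w)$ is defined over $k^\partial$.*

*Then $\lambda_Z(x')\approx0$.*

Note that $x'$ is not assumed to be thin.

*Proof.* The torsor $X'\times_X\tau X$ is the push-out of $\tau X'$ along $d\pi$. The torsor $a^*A_w$ is its push-out along $a^*w=\eta\circ d\pi$. So there is a morphism
$$\Psi:X'\times_X\tau X\to A_w$$
over $a$, equivariant with respect to $\eta:\pi^*T_X\to\mathcal O$.

By (H4) the point $(x',\partial x)$ is integral. Hence $\tilde y=\Psi(x',\partial x)$ is integral. It is the image of $\partial y$, where $y=a(x')$.

Let $V$ be a reduced irreducible component of $Z$, and put $p=a(V)$. Since $\eta$ vanishes on $V$, the map $\Psi$ is constant on the fibres over $V$. It thus induces a map from the projective variety $V$ to the affine line $(A_w)_p$, whose image is a point $q$. Therefore
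$$\lambda_V(x')\lesssim\lambda_q(\tilde y)\lesssim\lambda_p(y).\tag{2}$$

*Case (I).* Compactify $A_w$ to a $\mathbb P^1$-bundle over $A$. The section at infinity $H$ is nef, and $h_H(\tilde y)=0$. Let $P$ be the closure of $\tilde y$.

If $P$ were disjoint from $H$, the torsor would become trivial on a desingularization $\tilde P$. This is impossible: $P$ maps onto $a(X')$, so $H^1(A,\mathcal O)\to H^1(\tilde P,\mathcal O)$ is injective. Thus $H|_P\ne0$. Lemma 4.1 gives $\lambda_q(\tilde y)\approx0$ if $q\in P$, and this is trivial if $q\notin P$.

*Case (II).* Here the argument follows Yamanoi [Y1]. We have $A_w=A\times\mathbb A^1$, with $\tilde y=(y,y^*w/dt)$ and $q=(p,p^*w/dt)$. By integrality, $y^*w/dt\in k$. If it differs from $p^*w/dt$, then $\lambda_q(\tilde y)\approx0$.

Otherwise translate so that $p=0$. Then $y^*w=0$. Let $\phi$ be the formal primitive of $w$ vanishing at $0$, and put $J_\ell=(\phi)+\mathfrak m_0^\ell$.

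The point $y$ is a sequence of maps from curves to complex abelian varieties. The function $\phi$ vanishes identically on every branch of these curves through $0$. Hence $\lambda_{J_\ell}(y)\approx\ell\lambda_0(y)$.

Let $Y=a(X')$ and $e=\dim Y$. Since $w|_Y\ne0$, the function $\phi$ vanishes identically on no branch of $Y$ at $0$. So $\mathcal O_Y/J_\ell$ has length $O(\ell^{e-1})$. For $L$ ample, there is then a nonzero section of $J_\ell\cdot\mathcal O_Y(mL)$ with $m=O(\ell^{(e-1)/e})$. The normalized mass of $\lambda_0(y)$ is at most $m\,h_L(y)/\ell$, which tends to $0$.

In all cases (2) gives $\lambda_V(x')\approx0$. ∎

## 5. Periods of spectral forms

Let $\eta$ be a holomorphic one-form on a smooth projective variety $Y$, possibly disconnected. Let $A(\eta)$ be the quotient of $\operatorname{Alb}(Y)$, the product over the components, by the largest abelian subvariety on which $\eta$ vanishes. Let $w$ be the induced form.

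Then $H^1(A(\eta),\mathbb Q)$ is the smallest Hodge substructure of $H^1(Y,\mathbb Q)$ whose complexification contains $\eta$. The map $Y\to A(\eta)$ contracts exactly the irreducible subvarieties on which $\eta$ pulls back to zero.

For a family $(Y_m,\eta_m)$ over a smooth variety $M$, perform this construction at the geometric generic point and spread it out after an étale base change. Call the family *full* if the Gauss–Manin derivative
$$\nabla w:T_M\to H^1_{\rm dR}(A(\eta)/M)$$
has image exactly $\mathrm{Fil}^1$ at a general point.

Let $X$ be a smooth complex projective variety of dimension $d$, with Kähler form $\omega$. A Higgs bundle $(E,\theta)$ is a coherent sheaf on $T^*X$ whose reduced support $\Sigma$ is finite over $X$. Let $\tilde\Sigma$ be the disjoint union of desingularizations of the components of $\Sigma$. Let $\eta$ be the pull-back of the Liouville form to $\tilde\Sigma$. Over a general point of $X$, the branches of $\eta$ are the distinct eigenforms $\eta_i$ of $\theta$. Write $e_i$ for the projectors onto the generalized eigenspaces, and $r_i$ for their ranks.

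**Proposition 5.1.** *Let $\mathcal M$ be a reduced irreducible component of the moduli space of stable Higgs bundles on $X$ with vanishing rational Chern classes. The family $(\tilde\Sigma,\eta)$, defined over a variety étale over $\mathcal M$, is full.*

This is a form of the complete integrability of the Hitchin system, studied in higher dimension by Donagi–Markman and Arapura. We need it for arbitrarily singular and non-reduced spectral varieties.

*Proof.* Work at a very general point $(E,\theta)$ of $\mathcal M$, with tangent space $\mathcal T$.

*Step 1: the image lies in $\mathrm{Fil}^1$.* The Liouville form defines a holomorphic form $\hat\eta$ on the total space of the family $\tilde\Sigma$. For $v\in\mathcal T$ with a lift $\tilde v$ of type $(1,0)$, the class $\nabla_v\eta$ is represented by the restriction $\dot\eta$ of $\iota_{\tilde v}d\hat\eta$ to the fibre.

Since $d\hat\eta$ vanishes on the fibres, $\dot\eta$ is independent of the lift. Hence it is holomorphic. Its branches are the derivatives $\dot\eta_i$ of the eigenforms.

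*Step 2: $\mathcal T$ is symplectic* (compare [Fu]). Put $D''=\bar\partial+\theta$ and $D'=\partial_E+\theta^*$, using the harmonic metric. Their Laplacians agree [Sim1, §2]. By [Sim2, §10], the moduli space is formally the cone of harmonic $\operatorname{End}E$-valued one-forms $u$ such that $[u,u]$ has zero harmonic part. At our point the reduced cone is the linear space $\mathcal T$.

Define $Ju=(-1)^{p+1}u^*$ on forms of type $(p,q)$. This is an antilinear isometry that preserves brackets and satisfies $JD''=-D'J$. It therefore preserves $\mathcal T$. Put
$$\sigma(u,v)=\int_X\operatorname{tr}(u\wedge v)\wedge\omega^{d-1}.$$
Then $\sigma(u,Ju)$ is a nonzero constant times $\|u\|^2$. So $\sigma$ is nondegenerate on $\mathcal T$.

*Step 3: twisting.* The image of $H^1(\Sigma)\to H^1(\tilde\Sigma)$ is a Hodge substructure. It consists of the classes whose two pull-backs to a desingularization of $\tilde\Sigma\times_\Sigma\tilde\Sigma$ agree [Del, §8.2]. It contains $\eta$, and hence contains $H^1(A(\eta))$.

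Let $\alpha\in H^{0,1}(A(\eta))$. Since $\Sigma\to X$ is finite, there is an open cover of $X$ for which $\alpha$ is represented by a Čech cocycle $(c_{UV})$ of locally constant functions on $\Sigma|_{U\cap V}$. These functions act on $E$ as holomorphic endomorphisms commuting with $\theta$. Regluing by $\exp(sc_{UV})$ gives a deformation of $(E,\theta)$, which stays in $\mathcal M$ for small $s$. Let $u_\alpha\in\mathcal T$ be its tangent vector.

Using a partition of unity on $X$, write $c_{UV}=f_U-f_V$. Each $f_U$ is both a smooth endomorphism of $E|_U$ commuting with $\theta$ and a smooth function on $\tilde\Sigma|_U$. Up to a common sign, $u_\alpha=[\bar\partial f_U]$ and $\alpha=[df_U]$.

Differentiate $\operatorname{tr}(e_i\theta)=r_i\eta_i$ along $v\in\mathcal T$. The derivative of the projector $e_i$ is off-diagonal, so $\operatorname{tr}(\dot e_i\theta)=0$. Hence $\operatorname{tr}(e_i\dot\theta)=r_i\dot\eta_i$, and
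$$\sigma(u_\alpha,v)=\int_X\operatorname{tr}(\bar\partial f_U\wedge\dot\theta)\wedge\omega^{d-1}=\int_{\tilde\Sigma}r\,\alpha\wedge\dot\eta\wedge\omega^{d-1}.\tag{3}$$
Here $r$ is the positive locally constant function on $\tilde\Sigma$ given by the ranks $r_i$.

*Step 4: surjectivity.* Suppose that the forms $\dot\eta$ do not span $H^{1,0}(A(\eta))$. Then some $\alpha\ne0$ makes (3) vanish for all $v$. By Step 2, $u_\alpha=0$. So there is a smooth endomorphism $\gamma$ of $E$, commuting with $\theta$, such that each $\gamma-f_U$ is holomorphic.

The branches $r_i^{-1}\operatorname{tr}(e_i\gamma)$ define a function $\psi$ on a dense Zariski open subset of $\tilde\Sigma$. The function $\psi-f_U$ is holomorphic. It is locally bounded, being an average of eigenvalues of $\gamma-f_U$, so it extends holomorphically to $\tilde\Sigma|_U$. Thus $\psi$ is smooth on $\tilde\Sigma$ and $\bar\partial\psi=\bar\partial f_U$. This gives $\alpha=0$, a contradiction. ∎

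Fullness is an algebraic property, so it makes sense over $k$.

**Lemma 5.2.** *Let $M$ be a smooth affine $k$-variety, $A\to M$ an abelian scheme and $w$ a relative invariant form. Suppose $\nabla w(T_{M/k})=\mathrm{Fil}^1$ everywhere. Then there is $m\in M(k)$ such that either $\mathrm{ks}(w_m)\ne0$ or $(A_m,w_m)$ is defined over $k^\partial$.*

*Proof.* Extend $\partial$ to a derivation $\delta$ of $\mathcal O(M)$. The section $\nabla_\delta w\bmod\mathrm{Fil}^1$ is independent of the extension, and its value at $m$ is $\pm\mathrm{ks}(w_m)$. We may assume that it vanishes identically.

By hypothesis, we can then correct $\delta$ by a vector field on $M/k$ so that $\nabla_\delta w=0$. For every vector field $v$ on $M/k$, flatness gives
$$\nabla_\delta\nabla_vw=\nabla_{[\delta,v]}w\in\mathrm{Fil}^1.$$
So $\nabla_\delta$ preserves $\mathrm{Fil}^1$. That is, the Kodaira–Spencer class of $\delta$ is zero.

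After an étale base change, we have a classifying map $\mu$ from $M$ to an affine open subset $\mathcal N$ of the fine moduli scheme over $\mathbb Q$ of polarized abelian varieties with level structure and a one-form. The two vanishings just proved say that $\delta$ kills $\mu^*\mathcal O(\mathcal N)$.

Hence the kernel of $\mathcal O(\mathcal N)\otimes k\to\mathcal O(M)$ is stable under $1\otimes\partial$, and so it is defined over $k^\partial$. The $k^\partial$-points are then dense in the closure of $\mu(M)$. One of them lies in the constructible set $\mu(M)$. ∎

## 6. Thin generic points exclude semisimple monodromy

**Theorem 6.1.** *Let $X$ be a smooth projective $k$-variety with a thin generic point $x$. For any isomorphism $k\cong\mathbb C$, the group $\pi_1(X)$ has no Zariski-dense representation in a nontrivial adjoint simple complex group $G$.*

*Proof.* The existence of such a representation does not depend on the isomorphism. Indeed, its coefficients lie in a finitely generated ring, which embeds in the integers of some $\ell$-adic field. The representation then extends to the étale fundamental group, in which every topological fundamental group is dense.

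So we may take $X$ to be a very general fibre of a model $\mathcal X\to B$. Suppose that $\rho:\pi_1(X)\to G(\mathbb C)$ is dense. Regard it as an $\mathrm{SL}_N$-representation through the adjoint action. It is irreducible on every subgroup of finite index.

### Case 1: $\rho$ is not isolated in the $\mathrm{SL}_N$-character variety

*Choice of a family.* The Betti and Dolbeault moduli spaces are homeomorphic [Sim2]. Homeomorphisms of complex varieties preserve irreducible components [GL, Lemma A.8]. The Betti space is affine, so the Higgs bundle of $\rho$ lies on a noncompact component of the $\mathrm{SL}_N$ Dolbeault space. Since the Hitchin map is proper, a general Higgs field on this component is traceless and not nilpotent.

We may therefore choose $\mathcal M$ as in Proposition 5.1, containing the Higgs bundle of $\rho$, whose general member has distinct eigenforms $\eta_1,\dots,\eta_s$ with $s\ge2$. By openness of stability, a very general member stays stable on all finite étale covers. Its local system is thus irreducible on every generically finite cover.

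Over the geometric generic point of $\mathcal M$, let $X^\nu\to X$ be the normalization in the field generated by the $\eta_i$. It is Galois, and its group permutes the $\eta_i$ faithfully. Choose a desingularization $X'\to X^\nu$, with induced map $\pi:X'\to X$, such that:

- the generalized eigenspaces extend to subbundles $E_i\subset\pi^*E$;
- the eigenforms define morphisms $q_i:X'\to\tilde\Sigma$.

Let $Z_{ij}$ be the zero scheme of $\eta_i-\eta_j\in H^0(X',\pi^*\Omega^1_X)$. Let $\Delta_{ij}\subset X$ be the divisorial part of $\pi(Z_{ij})$, and put $\Delta=\bigcup\Delta_{ij}$. The nonconstant map $a_{ij}:X'\to A(\eta_i-\eta_j)$ sends $Z_{ij}$ to a finite set.

The flat morphism of Hodge structures $q_i^*-q_j^*$ maps $H^1(A(\eta))$ onto $H^1(A(\eta_i-\eta_j))$. By Proposition 5.1, each family $\eta_i-\eta_j$ is therefore full.

The cover $X^\nu\to X$ is étale where the $\eta_i$ are distinct. By purity it is étale outside $\Delta$. The eigenprojectors on $X^\nu$ are regular over $X\setminus\Delta$, by Hartogs' theorem.

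Let $D$ be the divisor of the determinant of $\bigoplus E_i\to\pi^*E$. It has three properties.

- Its support lies in both $\pi^{-1}(\Delta)$ and $\bigcup Z_{ij}$.
- It is nonzero, since otherwise $\pi^*(E,\theta)$ would decompose.
- It is nef. Indeed $D\equiv-\sum c_1(E_i)$, and on every curve $E_i$ is a Higgs subbundle of a semistable Higgs bundle of degree zero.

Spread all this out over a smooth affine $M$ étale over $\mathcal M$. Shrink $M$ so that the stated properties of $X^\nu$, $a_{ij}$ and $D$ hold at every point, as does fullness, and so that the numerical class of $\Delta_{ij,m}$ is independent of $m$. Transport these algebraic data to $k$.

*The point $x$ has a thin lift.* Fix $i\ne j$. Lemma 5.2 gives a point $m\in M(k)$ at which Proposition 4.2 applies to $\eta_i-\eta_j$. So $\lambda_{Z_{ij,m}}(x')\approx0$ for every lift $x'$ of $x$.

The preimage of $\Delta_{ij,m}$ in $X^\nu_m$ is covered by the Galois translates of the zero set of $\eta_i-\eta_j$. Hence $h_{\Delta_{ij,m}}(x)=0$.

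Heights depend only on numerical classes, so this equality holds for *all* $m\in M(k)$. Now fix one $m$. We have $\lambda_\Delta(x)\approx0$. By (H3), $x$ lifts to a thin generic point $x'$ of $X'$, and $\lambda_D(x')\approx0$.

*The contradiction.* By Corollary 3.4, the Albanese map $a:X'\to A$ is surjective with connected fibres. Each component of $D$ is contracted by some $a_{ij}$, so $e:=\dim a(D)<\dim A$.

We claim that $a(D)$ contains a prime divisor $Q$ such that $D$ contains every component of $a^*Q$ dominating $Q$. If $e=\dim X'-1$, then $a$ is birational and the claim is clear.

Otherwise cut $X'$ down to a surface, using $e$ general hyperplane sections from $A$ and $\dim X'-2-e$ general very ample divisors. On this surface $D$ is nonzero, nef, effective and contracted by $a$. If $e\le\dim A-2$, then $a$ is generically finite on the surface, which contradicts the Hodge index theorem. So $e=\dim A-1$, and the surface is fibred over a curve with connected fibres. By Zariski's lemma, $D$ restricts to a rational combination of whole fibres. This proves the claim.

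Thus $a^*Q$ is supported on $D$ and on the preimage of a set of codimension at least two. By Theorem 3.1(2), $h_Q(a(x'))=0$. Since $2Q$ is base-point free, this contradicts (H2).

### Case 2: $\rho$ is isolated

Then $\rho$ is also isolated in the $G$-character variety, and is defined over a number field $E$. There are only finitely many isolated points. So we may replace $B$ by a finite étale cover $B^\circ$ of an open subset, over which $\mathcal X^\circ\to B^\circ$ is smooth with a section, and such that $\pi_1(B^\circ)$ fixes the class of $\rho$.

The centralizer of the image of $\rho$ is trivial. Hence $\rho$ extends uniquely to
$$\tilde\rho:\pi_1(\mathcal X^\circ)\to G(E).$$

**Case 2a: $\tilde\rho$ is unbounded at some finite place.** A bounded normal subgroup of a dense unbounded subgroup of a simple group is finite [Bru, Lemma 5.4]. So $\rho$ is unbounded too. By (H3), we may pass to a finite étale cover and assume that the image is torsion-free.

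We use the spectral cover constructed in [CDY] in the proof of the reduction theorem. It is a finite Galois cover $\pi:\mathcal X^\nu\to\mathcal X^\circ$ with distinct forms $\eta_i\in H^0(\pi^*\Omega^1_{\mathcal X^\circ})$, logarithmic at infinity, such that:

- $\pi$ is étale outside $\bigcup_{i\ne j}\{\eta_i=\eta_j\}$;
- on a smooth projective variety mapping to $\mathcal X^\nu$, the representation $\tilde\rho$ is bounded if and only if all the $\eta_i$ pull back to zero.

Let $\mathcal X'$ be a desingularization of $\mathcal X^\nu$, and let $X'$ be a component of its fibre over $k$. The $\eta_i$ come from the quasi-Albanese variety of $\mathcal X'$, which is defined over $\mathbb C$. Being projective, $X'$ maps into a translate of its maximal abelian subvariety.

Suppose the relative form induced by $\eta_i-\eta_j$ on $X'$ is nonzero. Divide by the largest abelian subvariety on which the corresponding invariant form vanishes. Then Proposition 4.2(II) applies to this relative form. If instead the relative form is zero, then $\eta_i-\eta_j$ is a nonzero section on $X'$ of the trivial bundle pulled back from $\Omega^1_B$, so it vanishes nowhere.

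By (H3), $X'$ has a thin generic point. By Corollary 3.4, the Stein factorization of $X'\to\prod A(\eta_i)$ is an abelian variety. On the other hand, it is the Katzarkov–Zuo reduction of the pull-back of $\rho$. For an unbounded, dense, torsion-free representation in an absolutely simple group, this reduction is positive-dimensional and of general type [Bru, Corollary 5.5]. This is a contradiction.

**Case 2b: $\tilde\rho$ is bounded at all finite places.** By Schur's lemma, an $\mathrm{SL}_N$-representation of $\pi_1(\mathcal X^\circ)$ extending $\rho$ is determined up to a character with values in $\mu_N$. So $\tilde\rho$ and all its Galois conjugates are rigid.

They therefore underlie polarized complex variations of Hodge structure [Moc, Chapter 10]. Being integral, $\tilde\rho$ is a complex direct factor of a polarized $\mathbb Z$-variation, by the proof of [Sim1, Theorem 5]. After a finite étale cover, this variation has unipotent local monodromy.

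Let $\Lambda$ be its Griffiths line bundle, extended canonically to a normal crossing compactification. The Arakelov inequality [JZ] gives
$$\deg x_n^*\Lambda\le c\,\big(g(C_n)+\#\,b_n^{-1}(B\setminus B^\circ)\big)=o(T_n),$$
with $c$ depending only on the Hodge numbers. So $h_\Lambda(x)\le0$.

But the period map is nonconstant on $X$, since $\rho$ has infinite image. On the projective variety $X$, the bundle $\Lambda$ is the pull-back of an ample $\mathbb Q$-line bundle on the period image [Gri, §9]. Thus $\kappa(X,\Lambda)>0$, which contradicts (H2). ∎

## 7. Proof of the main results

We use the following structure theorem [Bru, Proposition 3.13 and Theorem 3.14].

**(S)** *A smooth projective variety with a big local system has a finite étale cover $X'$ with a fibration $\phi:X'\to X_1$ whose general fibre has maximal Albanese dimension. The base $X_1$ is normal projective, of general type or a point, and carries a large local system with semisimple algebraic monodromy group.*

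**Proposition 7.1.** *A smooth projective $k$-variety with a big local system and a thin generic point has a finite étale cover birational to an abelian variety.*

*Proof.* Apply (S) and (H3). If $\dim X_1>0$, a further finite étale cover has a dense representation in a nontrivial adjoint simple group. This contradicts Theorem 6.1. So $X'$ has maximal Albanese dimension, and Corollary 3.4 applies. ∎

### Proof of Theorem A

In case (b), put $Z=\mathrm{Sp}(X)$. It is closed by [Bru, Theorem 1] and is Galois-stable.

In case (a), apply (S) to a desingularization of $X$. Let $Z'\subset X'$ be the closure of the union of:

- $\mathrm{Sp}(X')$ and $\phi^{-1}(\mathrm{Sp}(X_1))$;
- the preimage of the complement of a smooth dense open subset of $X_1$ over which $\phi$ is smooth;
- the locus where the relative Albanese map of $\phi$ is not quasi-finite.

By [Bru, Theorems 1 and 2], $Z'\ne X'$. Let $Z\ne X$ be the union of the Galois conjugates of the image of $Z'$ and of the locus over which the desingularization is not an isomorphism. Then $Z\supset\mathrm{Sp}(X)$.

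Let $\mathcal Z_0\subset\mathcal X$ be the closure of the image of $Z$. Choose a countable algebraically closed field $k_0\subset\mathbb C$ over which $f$ and $\mathcal Z_0$ are defined. Choose proper closed $k_0$-subsets $S_1\subset S_2\subset\cdots$ of $S$ such that every proper closed $k_0$-subset lies in some $S_n$.

We claim that for some $n$,
$$\deg x^*L\le n\,\big(g(C)+1+\deg(f\circ x)^*L_S\big)\tag{4}$$
for all curves not contained in $\mathcal Z=\mathcal Z_0\cup f^{-1}(S_n)$.

Otherwise choose a counterexample $x_n:C_n\to\mathcal X$ for each $n$, and apply §2 with $T_n=\deg x_n^*L$. The maps $f\circ x_n$ define a point of $S(k)$ that is generic over $k_0$. The fields $k$ and $\overline{\mathbb C(S)}$ are isomorphic over $k_0(S)$, so we may identify the fibre over this point with $X$.

The $x_n$ then define a thin point $x\in(X\setminus Z)(F)$ with $h_L(x)=1$. Its Zariski closure $Y$ over $k$ is positive-dimensional, by (H2).

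In case (b), a desingularization of $Y$ is of general type and has a big local system. This contradicts Proposition 7.1.

In case (a), lift $x$ to a thin point of $X'$, with closure $Y'\not\subset Z'$. If $\phi(Y')$ is positive-dimensional, it is of general type and has a large local system. If $\phi(Y')$ is a point, then $Y'$ is of general type and of maximal Albanese dimension, so its desingularization has a big local system. Both possibilities contradict Proposition 7.1. This proves (4).

Inequality (4) implies the inequality of Theorem A unless $g(C)\le1$ and $f\circ x$ is constant. In that case, apply (4) after composing $x$ with self-maps of $C$ of large degree. This shows that $x$ is constant. ∎

Corollary C is the case where $S$ is a curve, divided by $[K(P):K]$. Corollary D is the case where $S$ is a point.

### Proof of Corollary B

Write $K=\mathbb C(S)$ with $S$ smooth projective. Restrict rational sections to general complete intersection curves of a fixed type in $S$. Theorem A then shows that $(X\setminus Z)(K)$ has bounded height.

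Points of bounded height have homogeneous coordinates in a fixed finite-dimensional $\mathbb C$-subspace of $K$. So $(X\setminus Z)(K)$ is parametrized by the complex points of finitely many irreducible varieties $V$, through rational maps $V_K\dashrightarrow X$.

The closure $Y$ of the image of such a map is not contained in $Z$. Hence $Y$ is a point or of general type. By the Iitaka–Severi finiteness theorem [Mae, HM, KO], the field $\bar K(V)$ has only finitely many subfields that are function fields of $\bar K$-varieties of general type.

These subfields are permuted by $\operatorname{Aut}(\bar K/\mathbb C)$, so each is defined over $\mathbb C$. Thus $\bar K(Y)=\bar K(Y_0)$ inside $\bar K(V)$, for a dominant complex rational map $V\dashrightarrow Y_0$. Taking Galois invariants gives $K(Y)=K(Y_0)$.

The points parametrized by a dense open subset of $V$ therefore come from $Y_0(\mathbb C)$. Noetherian induction on $V$ finishes the proof. ∎

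## References

- [BP] D. Bertrand, A. Pillay, *A Lindemann–Weierstrass theorem for semi-abelian varieties over function fields*, J. Amer. Math. Soc. 23 (2010).
- [Bru] Y. Brunebarbe, *Hyperbolicity in presence of a large local system*, arXiv:2207.03283.
- [Bui] A. Buium, *Intersections in jet spaces and a conjecture of S. Lang*, Ann. of Math. 136 (1992).
- [CDY] B. Cadorel, Y. Deng, K. Yamanoi, *Hyperbolicity and fundamental groups of complex quasi-projective varieties (II)*, arXiv:2512.15367.
- [Ch] C.-L. Chai, *A note on Manin's theorem of the kernel*, Amer. J. Math. 113 (1991).
- [Del] P. Deligne, *Théorie de Hodge III*, Publ. Math. IHÉS 44 (1974).
- [Fu] A. Fujiki, *Hyperkähler structure on the moduli space of flat bundles*, Lecture Notes in Math. 1468 (1991).
- [Gao1] G. Gao, *A counting argument for the geometric Bombieri–Lang conjecture on ramified covers of abelian varieties*, arXiv:2511.17010.
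- [Gao2] G. Gao, *GCD and ABC inequalities for abelian varieties over function fields*, arXiv:2610.20379.
- [GL] Y.-N. Gau, J. Lipman, *Differential invariance of multiplicity on analytic varieties*, Invent. Math. 73 (1983).
- [Gri] P. Griffiths, *Periods of integrals on algebraic manifolds III*, Publ. Math. IHÉS 38 (1970).
- [HM] C. Hacon, J. McKernan, *Boundedness of pluricanonical maps of varieties of general type*, Invent. Math. 166 (2006).
- [JZ] J. Jost, K. Zuo, *Arakelov type inequalities for Hodge bundles over algebraic varieties I*, J. Algebraic Geom. 11 (2002).
- [Kaw] Y. Kawamata, *Characterization of abelian varieties*, Compositio Math. 43 (1981).
- [KO] S. Kobayashi, T. Ochiai, *Meromorphic mappings onto compact complex spaces of general type*, Invent. Math. 31 (1975).
- [Mae] K. Maehara, *A finiteness property of varieties of general type*, Math. Ann. 262 (1983).
- [Man] Yu. Manin, *Rational points of algebraic curves over function fields*, Izv. Akad. Nauk SSSR 27 (1963).
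- [MM] B. Mazur, W. Messing, *Universal extensions and one dimensional crystalline cohomology*, Lecture Notes in Math. 370 (1974).
- [Moc] T. Mochizuki, *Kobayashi–Hitchin correspondence for tame harmonic bundles and an application*, Astérisque 309 (2006).
- [Sil] J. Silverman, *Arithmetic distance functions and height functions in Diophantine geometry*, Math. Ann. 279 (1987).
- [Sim1] C. Simpson, *Higgs bundles and local systems*, Publ. Math. IHÉS 75 (1992).
- [Sim2] C. Simpson, *Moduli of representations of the fundamental group of a smooth projective variety II*, Publ. Math. IHÉS 80 (1994).
- [Xie] J. Xie, *Recent progress on the geometric Bombieri–Lang conjecture*, arXiv:2607.02165.
- [XY] J. Xie, X. Yuan, *The geometric Bombieri–Lang conjecture for ramified covers of abelian varieties*, arXiv:2308.08117.
- [Y1] K. Yamanoi, *On fundamental groups of algebraic varieties and value distribution theory*, Ann. Inst. Fourier 60 (2010).
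- [Y2] K. Yamanoi, *Holomorphic curves in algebraic varieties of maximal Albanese dimension*, Internat. J. Math. 26 (2015).
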